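\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LK}{\mathfrak k}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Si}{\Sigma^\infty}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cok}{Cok}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Bundles of Lie groups]{Bundles of Lie groups, framed bordism and string structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55Q45, 57R15, 55Q50, 19A22}

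\begin{abstract}
We show that a closed framed manifold of positive dimension has vanishing
$\alpha$-invariant if and only if it is framed bordant to a union of bundles
of special unitary groups, framed by left translation along the fibres. At
the prime two only $SU(2)$ is needed. This gives a Kahn-Priddy theorem for the
kernel of $\alpha$, which we relate to string classes of loop group bundles.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to show that compact Lie groups, once they are
allowed to vary in bundles, account for all of the stable homotopy groups of
spheres $\pi_n^s$ apart from the $\Z/2$ detected by the Dirac operator.

The question is suggested by string structures. In \cite{MurSte} Murray and
Stevenson gave a formula for Killingback's string class \cite{Kil} of a loop
group bundle. Their basic example is the path fibration of a simple, simply
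connected, compact group $K$, whose string class generates $H^3(K,\Z)$. When
$K=SU(2)$ this class is the difference between the left invariant string
structure of $K$ and the one that extends over the four-ball. Adding it turns
a boundary into a generator of $\pi_3^s=\Z/24$. One would like to know how
much of framed bordism can be produced in a similar way.

Single groups produce very little. The classes of Lie groups with their left
invariant framings were studied in \cite{Ger,AtiSmi}, and Ossa \cite{Oss}
proved that they are all annihilated by $72$. We consider instead a principal
$PU(p)$ bundle $P$ over a closed manifold $Y$, and the bundle of groups
$$
\Ad(P)=P\times_{PU(p)}SU(p).
$$
By left translation its tangent bundle is the pull-back of $TY\oplus\ad(P)$,
so a stable trivialisation of the latter frames it. Let
$\alpha\colon\pi_n^s\to KO_n$ be the index of the Dirac operator. For
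$n\geq1$ this is zero unless $n\equiv1,2$ modulo $8$, when its image is
$\Z/2$. Our main result, Theorem \ref{th:main}, is that {\em the framed
manifolds $\Ad(P)$, for $p$ prime, generate exactly the kernel of $\alpha$.}

In \cite{Sto} Stolz proved that the kernel of $\alpha$ on spin bordism
consists of bundles of quaternionic projective planes. Our result is the
counterpart for framed bordism. It does not follow from his, because a framed
manifold with $\alpha=0$ is already a spin boundary \cite{ABP}.

In \cite{KahPri} Kahn and Priddy proved that, at the prime two, the stable
homotopy of $MO(1)=\R P^\infty$ maps onto the positive stable stems; see
\cite{Bal} for a recent treatment. Our result supplies the next step, a
sequence
$$
\pi_n^s(MSO(3))\to\pi_n^s\stackrel{\alpha}{\to}KO_n
$$
which is exact at the prime two. Ray \cite{Ray} deduced from \cite{KahPri}
that every two-primary class arises by changing the framing of a boundary by
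a map to $SO$. This is the two-primary part of a conjecture of
G.~W.~Whitehead, whose odd-primary part is false \cite{Kna}. We show that the
map can be taken to have values in $\Spin$ precisely when $\alpha=0$. The
spin structure is then unchanged, and the string structure changes by the
string class of a loop group bundle. At an odd prime $p$ the bundles with
fibre $SU(p)$ provide a replacement for Whitehead's conjecture.

The proof uses Sullivan's splitting of $Q_0S^0$, the Barratt-Priddy theorem,
the Segal conjecture, and the classification by Tornehave and Bouc of Brauer
relations in $p$-groups. Approximating pieces of $Q_0S^0$ by classifying
spaces of $p$-groups is the method of \cite{KahPri} and of Priddy's
splittings of $SG$ and $G/O$ \cite{Pri}, which are the closest earlier
results. The link between the cokernel of $J$ and Brauer relations is also
classical. The new point is that every Brauer relation of a $p$-group comes
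from counting fixed points of conjugation on $SU(p)$. This is shown in
Sections \ref{sec:bundles} and \ref{sec:brauer}. Sections \ref{sec:cok} and
\ref{sec:im} treat the cokernel and the image of $J$, and Section
\ref{sec:main} puts them together.

\section{Some preliminaries}

\subsection{Framed manifolds}
A framing will mean a stable trivialisation of the tangent bundle. We write
$\Sph$ for the sphere spectrum, $QX=\Omega^\infty\Si X$, and $\pi_n^s(X)$ for
reduced stable homotopy. If $V\to B$ is a vector bundle of rank $d$ with Thom
space $B^V$, then $\pi_n^s(B^V)$ is the bordism group of closed manifolds $Y$
of dimension $n-d$, with a map to $B$ and a stable trivialisation of
$TY\oplus V$. Manifolds need not be connected.

The homomorphism $\alpha$ is induced by the unit $\Sph\to KO$. It depends only
on the underlying spin manifold, and it vanishes if that manifold has a metric
of positive scalar curvature \cite{Hit}.

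Let $D$ be a compact framed manifold with boundary $N$ of dimension $n$, and
let $g\colon N\to\Spin$ be a map to the stable spin group. Denote by
$[N,g]\in\pi_n^s$ the class of $N$ with its boundary framing changed by $g$.
The spin structure still extends over $D$, so $\alpha[N,g]=0$. When $D$ is a
disk this construction is the homomorphism $J\colon\pi_n(\Spin)\to\pi_n^s$.

Suppose that $n=4k-1$. Adams' real $e$-invariant
$e\colon\pi^s_{4k-1}\to\Q/\Z$ \cite{Ada} is, up to sign, the relative
$\hat A$-genus of a bounding spin manifold, divided by two if $k$ is odd
\cite{AtiSmi}. For $[N,g]$ we can use $D$. The relevant vector bundle on $D/N$
is pulled back from the bundle on the suspension of $N$ with clutching
function $g$. All products of its Pontrjagin classes therefore vanish and only
$p_k$ contributes. Let $x_k\in H^{4k-1}(SO,\Q)=H^{4k-1}(\Spin,\Q)$ be the
cohomology suspension of $p_k$, which is a primitive class. There is then a
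rational number $\kappa_k$, depending only on $k$, such that
\begin{equation}
\label{eq:e}
e[N,g]=\kappa_k\,\langle g^*x_k,[N]\rangle \mod\Z .
\end{equation}

\subsection{Burnside rings}
Let $\Gamma$ be a finite group and $A(\Gamma)$ the Grothendieck ring of finite
$\Gamma$-sets. For a subgroup $H$ the {\em mark}
$\phi_H\colon A(\Gamma)\to\Z$ counts the points fixed by $H$. An element is
determined by its marks. Segal \cite{Seg} identified $A(\Gamma)$ with the ring
of equivariant stable self-maps of the sphere, in such a way that $\phi_H$ is
the degree on $H$-fixed points.

Passing to homotopy orbits and then collapsing $B\Gamma$ to a point defines a
homomorphism
$$
\theta\colon A(\Gamma)\to[\Si B\Gamma_+,\Sph].
$$
It sends $[\Gamma/H]$ to the transfer $\Si B\Gamma_+\to\Si BH_+$ followed by
the collapse. Under $\theta$, pulling back along a homomorphism, and in
particular inflation $\Inf$ from a quotient, becomes composition with the map
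of classifying spaces. Induction $\Ind$ from a subgroup becomes composition
with the transfer.

A {\em Brauer relation} is an element of the kernel $\mathcal B(\Gamma)$ of
the map from $A(\Gamma)$ to the complex representation ring $R(\Gamma)$.
Equivalently, its marks vanish on all cyclic subgroups. The following result
is \cite[Corollary 6.16]{Bou}; see also \cite[Theorem 5.3]{BarDok}.

\begin{theorem}[Tornehave, Bouc]
\label{th:bouc}
If $\Gamma$ is a finite $p$-group then $\mathcal B(\Gamma)$ is spanned over
$\Z$ by elements $\Ind_H^\Gamma\Inf_F^H\Theta$, where $F$ is a quotient of a
subgroup $H$ of $\Gamma$ and one of the following holds.
\begin{enumerate}
\item $F\cong\Z/p\times\Z/p$ and $\Theta=[F/1]-\sum_I[F/I]+p[F/F]$, the sum
being over the subgroups $I$ of order $p$.
\item Either $p$ is odd and $F$ is the Heisenberg group of order $p^3$ and
exponent $p$, or $p=2$ and $F$ is dihedral of order at least $8$, and
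$$
\Theta=[F/I]-[F/IZ]-[F/I']+[F/I'Z].
$$
Here $Z$ is the centre of $F$, and $I$ and $I'$ are non-central,
non-conjugate subgroups of order $p$.
\end{enumerate}
\end{theorem}

Continue to let $\Gamma$ be a $p$-group, and let $IA(\Gamma)$ and $IR(\Gamma)$
be the augmentation ideals. The Segal conjecture, proved by Carlsson
\cite{Car}, and Atiyah's theorem \cite{Ati} give isomorphisms
$$
IA(\Gamma)\otimes\Z_p\cong[\Si B\Gamma,\Sph],
\qquad
IR(\Gamma)\otimes\Z_p\cong[\Si B\Gamma,KU],
$$
the first being induced by $\theta$. The unit $\Sph\to KU$ corresponds to
taking permutation representations. Neither group on the right changes when
its target is localised at $p$, since $B\Gamma$ has no reduced cohomology with
$\Z[1/p]$-module coefficients. As $\Z_p$ is flat over $\Z$ we conclude that
$\theta$ induces
\begin{equation}
\label{eq:segal}
\mathcal B(\Gamma)\otimes\Z_p\cong
\ker\bigl([\Si B\Gamma,\Sph_{(p)}]\to[\Si B\Gamma,KU_{(p)}]\bigr).
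\end{equation}

\subsection{The space $\Cok J$}
Fix a prime $p$ and let $\cQ$ be the localisation at $p$ of $Q_0S^0$, so that
$\pi_n(\cQ)$ is the $p$-primary part of $\pi_n^s$ for $n\geq1$. Sullivan showed
that $\cQ$ is a product of two spaces, called the image and the cokernel of
$J$. Proofs are in \cite[Chapter V]{May} and \cite[Chapter 5]{MadMil}, where
the equivalent component of degree one maps is used. We need the following
properties of the second factor.

\begin{theorem}[Sullivan]
\label{th:sullivan}
There is a simply connected space $C=\Cok J_p$, with based maps
$i\colon C\to\cQ$ and $r\colon\cQ\to C$ satisfying $ri\simeq1$, such that:
\begin{enumerate}
\item the composite of $i$ with the map $\cQ\to BU_{(p)}$ induced by the unit
is null-homotopic;
\item for $n\geq1$ the $p$-primary part of $\ker\alpha\subset\pi_n^s$ is the
sum of $i_*\pi_n(C)$ and the $p$-primary part of $J(\pi_n(\Spin))$;
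\item for $n=4k-1$ the group $i_*\pi_n(C)$ is the $p$-primary part of
$\ker e$.
\end{enumerate}
\end{theorem}

\section{Bundles of groups}
\label{sec:bundles}

Let $p$ be a prime, let $K=SU(p)$ with Lie algebra $\LK$, and let $G=PU(p)$ act
on $K$ and $\LK$ by conjugation. For a principal $G$ bundle $P\to Y$ put
$\Ad(P)=P\times_GK$ and $\ad(P)=P\times_G\LK$. Since $G$ acts by automorphisms,
the left invariant trivialisation $TK=K\times\LK$ is equivariant. A choice of
connection therefore identifies the tangent bundle of $\Ad(P)$ with the
pull-back of $TY\oplus\ad(P)$.

\begin{definition}
A {\em framed $SU(p)$ bundle} is a manifold $\Ad(P)$, with $Y$ closed, framed
by the pull-back of a stable trivialisation of $TY\oplus\ad(P)$. We call it
{\em flat} if, over each component of $Y$, the structure group of $P$ reduces
to a finite $p$-group.
\end{definition}

Give $\Ad(P)$ a connection metric which is bi-invariant on the fibres. The
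fibres are totally geodesic and have positive scalar curvature, so after
shrinking them the total space has positive scalar curvature. Hence
\begin{equation}
\label{eq:necessary}
\alpha(\Ad(P))=0
\end{equation}
for every framed $SU(p)$ bundle.

\subsection{The universal construction}
Embed $K$ equivariantly in an orthogonal representation $U$ of $G$, with normal
bundle $\nu$. Left translation gives an equivariant isomorphism
$\nu\oplus\LK\cong\nu\oplus TK=K\times U$. The Pontrjagin-Thom construction
then gives a $G$-map
\begin{equation}
\label{eq:b}
b\colon S^{U\oplus\LK}\to K^{\nu\oplus\LK}\cong K_+\wedge S^U\to S^U .
\end{equation}
Let $T_p=BG^{\LK}$ be the Thom space of the adjoint representation. For
example $T_2=MSO(3)$. Regard $b$ as a stable map $S^{\LK}\to S^0$, pass to
homotopy orbits and collapse $BG$ to obtain
$$
\lambda_p\colon\Si T_p\to\Si BG_+\to\Sph .
$$

An element $y\in\pi_n^s(T_p)$ is represented by a bundle $P\to Y$ and a stable
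trivialisation of $TY\oplus\ad(P)$. Over $Y$ the first map in \eqref{eq:b} is
the fibrewise collapse onto $\Ad(P)$, and its composite with the collapse onto
$Y$ is the collapse onto the total space. So $\lambda_p(y)$ is the class of the
framed $SU(p)$ bundle $\Ad(P)$. In particular the classes of these bundles form
an ideal of $\pi_*^s$, namely the image of $\lambda_p$.

We will say that a map from a spectrum $X$ to $\Sph$ is {\em flat} if it is a
finite sum of composites
$$
X\to\Si BF^{\LK}\to\Si T_p\stackrel{\lambda_p}{\to}\Sph
$$
in which $F$ is a finite $p$-subgroup of $G$. The flat maps form a subgroup of
$[X,\Sph]$, they remain flat after composition with any map $X'\to X$, and they
factor through $\lambda_p$. A flat element of $\pi_n^s$ is represented by a
flat framed $SU(p)$ bundle.

\subsection{Fixed points}
Let $\Gamma$ be a finite $p$-group and $\rho\colon\Gamma\to G$ a homomorphism.
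Restricting $b$ to $S^U\subset S^{U\oplus\LK}$ gives a $\Gamma$-equivariant
self-map of $S^U$, and hence an element $\beta_\rho\in A(\Gamma)$. By
construction $\theta(\beta_\rho)$ is the composite
$$
\Si B\Gamma_+\to\Si B\Gamma^{\LK}\to\Si T_p\stackrel{\lambda_p}{\to}\Sph
$$
whose first map is the zero section. It factors through
$\Si B\rho(\Gamma)^{\LK}$, so it is flat.

We compute the marks of $\beta_\rho$. If $\LK^H\neq0$ then on $H$-fixed points
the map factors through the inclusion of $S^{U^H}$ in a sphere of higher
dimension, and has degree zero. If $\LK^H=0$ then $K^H$ is finite, and at each
of its points the $H$-fixed part of $\nu$ is all of $U^H$. The isomorphism
$\nu\oplus\LK\cong U$ is the identity on this subspace, so every point of $K^H$
contributes $+1$ to the degree. Thus
\begin{equation}
\label{eq:marks}
\phi_H(\beta_\rho)=
\begin{cases}
|K^H| & \text{if $\LK^H=0$,}\\
0 & \text{otherwise.}
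\end{cases}
\end{equation}
Two cases will be used. If $\rho(H)$ lies in a maximal torus, as it does when
$\rho(H)$ is cyclic, the mark is $0$. If the only matrices fixed under
conjugation by $\rho(H)$ are scalars, then $K^H$ is the centre of $SU(p)$ and
the mark is $p$.

\section{Brauer relations}
\label{sec:brauer}

For a finite $p$-group $\Gamma$ let $L(\Gamma)\subset A(\Gamma)$ be the
subgroup of elements $a$ for which $\theta(a)$ is flat. These subgroups are
preserved by inflation and induction, and they contain the elements
$\beta_\rho$. We show that they contain the relations $\Theta$ of Theorem
\ref{th:bouc}. All the elements involved are Brauer relations, so it is enough
to compare marks on non-cyclic subgroups.

Put $\zeta=\exp(2\pi\sqrt{-1}/p)$ and index the standard basis $e_j$ of $\C^p$
by $j\in\Z/p$. Define unitary matrices by
$$
ue_j=\zeta^je_j,\qquad se_j=e_{j+1}.
$$
Then $s^{-1}us=\zeta u$. A matrix commuting with $u$ is diagonal. If it also
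commutes with $st$, for some invertible diagonal matrix $t$, then it is scalar.

\subsection{The elementary abelian group}
The images of $u$ and $s$ generate a subgroup $F\cong\Z/p\times\Z/p$ of $G$.
Let $\rho$ be its inclusion. The only non-cyclic subgroup is $F$ itself, and
$\phi_F(\beta_\rho)=p=\phi_F(\Theta)$ by \eqref{eq:marks}. Hence
$\Theta=\beta_\rho$ lies in $L(F)$.

\subsection{The Heisenberg group}
Let $p$ be odd and define $ve_j=\zeta^{j(j-1)/2}e_j$. Then $v^p=1$, $uv=vu$ and
$s^{-1}vs=vu$. The functions $1$, $j$ and $j(j-1)/2$ on $\Z/p$ are linearly
independent, so the images of $u$, $v$ and $s$ generate a copy $F$ of the
Heisenberg group in $G$. Its centre $Z$ is generated by $u$.

The non-cyclic subgroups of $F$ are $F$ itself and the $p+1$ normal subgroups
$$
E_\infty=\langle u,v\rangle,\qquad E_j=\langle u,sv^j\rangle\quad(j\in\Z/p).
$$
The subgroup $E_\infty$ is diagonal, and each of the others, including $F$,
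fixes only the scalars. So the element of $L(F)$ defined by the inclusion
$F\subset G$ has mark $0$ at $E_\infty$ and mark $p$ at every other non-cyclic
subgroup. Every automorphism of $F/Z$ lifts to $F$, so the automorphisms of $F$
permute the subgroups of order $p^2$ transitively. For each such subgroup $E$
we therefore have an element $\beta(E)\in L(F)$ with mark $0$ at $E$ and mark
$p$ at the other non-cyclic subgroups.

The non-central subgroups of order $p$ in a given $E$ are all conjugate in $F$,
so in Theorem \ref{th:bouc} we have $IZ\neq I'Z$. The relation $\Theta$ has
mark $-p$ at $IZ$, mark $p$ at $I'Z$, and no other non-zero mark. Hence
$$
\Theta=\beta(IZ)-\beta(I'Z)\in L(F).
$$

\subsection{The dihedral groups}
Let $p=2$, so that $G=SO(3)$. Let $F$ be a dihedral $2$-group of order at least
$4$, embedded in $SO(3)$ in the usual way, and let $\beta_F\in L(F)$ be the
corresponding element. Every non-cyclic subgroup of $F$ contains a Klein
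four-group, which fixes no non-zero vector of $\LK=\R^3$ and only the points
$\pm1$ of $SU(2)$. So $\beta_F$ has mark $2$ at every non-cyclic subgroup.

Put $\delta_F=\beta_F$ if $|F|=4$, and
$\delta_F=\beta_F-\Inf_{F/Z}^F\beta_{F/Z}$ if $|F|\geq8$. In the second case
every non-cyclic subgroup contains $Z$, and its image in $F/Z$ is cyclic
exactly when it has order $4$. In both cases, then, $\delta_F\in L(F)$ has mark
$2$ at the Klein four-groups and mark $0$ elsewhere.

Now let $|F|\geq8$. There are two conjugacy classes of Klein four-groups,
represented by $IZ$ and $I'Z$, and each of these groups has index two in its
normaliser. So $\Theta$ has mark $-2$ on the first class, mark $2$ on the
second, and no other non-zero mark. Let $F'$ be the dihedral subgroup of index
two containing $I$. It contains the four-groups of the first class and none of
the second. Therefore $\Ind_{F'}^F\delta_{F'}$ has mark $4$ on the first class
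and no other non-zero mark, and
$$
\Theta=\delta_F-\Ind_{F'}^F\delta_{F'}\in L(F).
$$

Together with Theorem \ref{th:bouc} the three calculations give

\begin{theorem}
\label{th:brauer}
If $a$ is a Brauer relation of a finite $p$-group $\Gamma$ then the map
$\theta(a)\colon\Si B\Gamma_+\to\Sph$ is flat.
\end{theorem}

\section{The cokernel of $J$}
\label{sec:cok}

We keep the notation of Theorem \ref{th:sullivan}, and let
$\epsilon\colon\Si\cQ\to\Sph_{(p)}$ be the evaluation map. Let $X$ be a finite
connected complex and $c\colon X\to C$ a based map. We claim that the stable
map $\epsilon\circ\Si(ic)$, which is adjoint to $ic$, is the localisation of a
flat map.

By the Barratt-Priddy theorem \cite{BarPri} there is a map
$B\Sigma_\infty\to Q_0S^0$ inducing an isomorphism on homology. Hence $\Si\cQ$
is the localisation at $p$ of $\Si B\Sigma_\infty$. As $X$ is finite,
$\Si(ic)$ factors through the localisation of $\Si B\Sigma_m$ for some $m$. Let
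$\Gamma$ be a Sylow $p$-subgroup of $\Sigma_m$. By the transfer, the map
$\Si B\Gamma\to(\Si B\Sigma_m)_{(p)}$ has a section. So if
$j\colon B\Gamma\to\cQ$ is the restriction of the Barratt-Priddy map, there is
a stable map
$$
y\colon\Si X\to\Si B\Gamma
\quad\text{with}\quad
\Si j\circ y=\Si(ic).
$$
The group $[\Si X,\Si B\Gamma]$ is a finite $p$-group, so $p^ly=0$ for some $l$.

Consider the map
$$
\xi=\epsilon\circ\Si(irj)\colon\Si B\Gamma\to\Sph_{(p)} .
$$
Because $ri\simeq1$ we have
$$
\xi\circ y=\epsilon\circ\Si(iric)=\epsilon\circ\Si(ic).
$$
The adjoint of $\xi$ factors through $i$, so $\xi$ is zero in $K$-theory by
Theorem \ref{th:sullivan}(1). It follows from \eqref{eq:segal} that
$\xi=\theta(a)+p^l\xi'$ for some $a\in\mathcal B(\Gamma)$ and some $\xi'$.
Here we regard $\Si B\Gamma$ as a summand of $\Si B\Gamma_+$. Therefore
$$
\epsilon\circ\Si(ic)=\theta(a)\circ y
$$
after localisation, and the right hand side is flat by Theorem
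\ref{th:brauer}. This proves the claim. When $X=S^n$ the element
$\theta(a)\circ y$ of $\pi_n^s$ is $p$-primary, so it equals $i_*c$.

The claim also gives a splitting of spaces. Since $C$ is simply connected with
finite homotopy groups, we can take it to have finite connected skeleta $C_m$.
Complete everything at $p$. The homotopy classes of maps $\Si C_m\to\Si T_p$
which lift $\epsilon\circ\Si i$ through $\lambda_p$ form a non-empty closed
subset of a finitely generated $\Z_p$-module. By compactness there is a
compatible family of such lifts, and for the same reason the $\lim^1$ terms
vanish. So $\epsilon\circ\Si i$ lifts over all of $C$. The adjoint of the lift
is a map $C\to(QT_p)^\wedge_p$ whose composite with
$r\circ\Omega^\infty\lambda_p$ is $ri\simeq1$. In summary:

\begin{theorem}
\label{th:cok}
For every prime $p$, each element of $i_*\pi_n(\Cok J_p)\subset\pi_n^s$ is
represented by a flat framed $SU(p)$ bundle. The space $\Cok J_p$ is a homotopy
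retract of the $p$-completion of $QT_p$.
\end{theorem}

\section{The image of $J$}
\label{sec:im}

\subsection{Bundles of three-spheres}
\label{sec:spheres}
Take $p=2$ and let $V=\ad(P)$ be an oriented Euclidean three-plane bundle over a
compact base $B$. Then $\R\oplus V$ is a bundle of quaternion algebras and
$\Ad(P)$ is its unit sphere bundle. Embed $\R\oplus V$ in a trivial bundle. Left
multiplication by a unit quaternion, extended by the identity on the orthogonal
complement, defines a map $\Ad(P)\to SO$. It is constant on the identity
section, so it descends to the quotient by that section, which is the Thom
space $B^V$. This space is simply connected and we obtain a based map
$$
\gamma\colon B^V\to\Spin,
$$
natural up to homotopy. We use the same letter for its pull-back to $\Ad(P)$.

Suppose that $N=\Ad(P)$ is a framed $SU(2)$ bundle over $Y$. The unit disk
bundle $D$ of $\R\oplus V$ has tangent bundle pulled back from
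$TY\oplus V\oplus\R$, so $D$ is framed too. At a point $q$ of $N$, left
multiplication by $q$ carries $\R$ to the normal line of $N$ in $D$, and on $V$
it is the left invariant trivialisation of the tangent space of the fibre. So,
with the appropriate convention for the action of maps on framings, the framing
of $N$ is the boundary framing changed by $\gamma$. If $y\in\pi_n^s(MSO(3))$ is
the class defined by $Y$, this says that
\begin{equation}
\label{eq:reframe}
\lambda_2(y)=[N,\gamma].
\end{equation}
The map $N\to MSO(3)$ sends the fundamental class of $N$ to the Hurewicz image
of $y$, up to a sign fixed by conventions. When $n=4k-1$ it follows from
\eqref{eq:e} that
\begin{equation}
\label{eq:elambda}
e(\lambda_2(y))=\pm\kappa_k\,\langle\gamma^*x_k,y\rangle \mod\Z .
\end{equation}

\subsection{Eigenspaces}
We now construct a class $y$ for which $\langle\gamma^*x_k,y\rangle$ is the value
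of $x_k$ on a generator of $\pi_{4k-1}(SO)$. The construction is of the kind
used in the stable splitting of Stiefel manifolds \cite{Mil}.

Fix $m>2k$. Let $\Gr$ be the Grassmannian of unoriented two-planes in $\R^{2m}$,
let $\Pi$ be its tautological bundle and put $\sigma=\Lambda^2\Pi$. Define
$$
W=\{(A,\Pi)\in SO(2m)\times\Gr\mid A|_\Pi=-1\}.
$$
Restriction of $A$ to $\Pi$ is a fibrewise submersion from $SO(2m)\times\Gr$ onto
the bundle of isometric embeddings $\Pi\to\R^{2m}$, and $W$ is the preimage of a
section. So $W$ is a closed submanifold with normal bundle
$$
\mathfrak{so}(\Pi)\oplus\Hom(\Pi,\Pi^\perp)\cong\sigma\oplus T\Gr .
$$
The projection $W\to SO(2m)$ thus has stable normal bundle $\sigma$. As
$\sigma\oplus\Pi$ is canonically oriented, the Pontrjagin-Thom construction
gives a stable map
$$
\mu\colon\Si SO(2m)_+\to\Si W^\sigma\to\Si\Gr^{\sigma}
\to\Si\Gr^{\sigma\oplus\Pi}\to\Si MSO(3).
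$$

To compute it put $M=S^1\times\CP^{2k-1}$, with $\CP^{2k-1}\subset\CP^{m-1}$.
Define $h\colon M\to SO(2m)$ by letting $h(z,\ell)$ be multiplication by $z$ on
the complex line $\ell$ and the identity on $\ell^\perp$. This map factors
through the suspension $\Sigma(\CP^{2k-1}_+)$, so the class
$w=h_*[M]\in H_{4k-1}(SO(2m),\Q)$ is primitive. The bundle which $h$ defines on
$S^2\wedge\CP^{2k-1}_+$ is the real bundle underlying the product of the Bott
class with the tautological line bundle. Its complexification has top Chern
character $\pm2/(2k-1)!$, so $\langle x_k,w\rangle\neq0$.

The matrix $h(z,\ell)$ has eigenvalue $-1$ only when $z=-1$, and then the
eigenspace is $\ell$. At such a point the image of the tangent space of $W$,
translated to the Lie algebra, is
$\mathfrak{so}(\ell^\perp)\oplus\Hom(\ell,\ell^\perp)$, while the derivative of
$h$ with respect to $z$ spans $\mathfrak{so}(\ell)$. Hence $h$ is transverse to
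$W\to SO(2m)$, with fibre product $\{-1\}\times\CP^{2k-1}$. It follows that
$\pm\mu_*w$ is represented by the map $M\to\Gr^{\sigma\oplus\Pi}$ which sends
$(z,\ell)$ to the unit quaternion
$$
z\in\C=\R\oplus\sigma_\ell\subset\R\oplus\sigma_\ell\oplus\ell .
$$
Left multiplication by this quaternion rotates both $\C$ and $\ell$ by $z$. So
the composite of this map with $\gamma$ is the sum of $h$ and a map which
factors through $S^1$. As $x_k$ is primitive and has degree greater than one, we
obtain
\begin{equation}
\label{eq:mu}
\langle\gamma^*x_k,\mu_*w\rangle=\pm\langle x_k,w\rangle .
\end{equation}

The primitive classes in $H_{4k-1}(SO(2m),\Q)$ form a line, spanned by the
Hurewicz image of a generator $f$ of
$\pi_{4k-1}(SO(2m))=\pi_{4k-1}(\Spin)=\Z$. Since $w\neq0$, equation
\eqref{eq:mu} also holds with $f$ in place of $w$. Put $y=\pm\mu\circ\Si f$.
Comparing \eqref{eq:elambda} with \eqref{eq:e} for the disk, and choosing the
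sign suitably, gives

\begin{theorem}
\label{th:im}
For every $k\geq1$ there is a framed $SU(2)$ bundle of dimension $4k-1$ which
has the same $e$-invariant as a generator of the image of $J$.
\end{theorem}

\subsection{An example}
When $k=1$ the base is a point and the bundle is $SU(2)$ itself. For $k=2$ take
the oriented three-plane bundle $V\to\CP^2$ with $w_2(V)\neq0$ and $p_1(V)=-3$,
for which $T\CP^2\oplus V$ is stably trivial. The calculation above, on the
maximal torus of $SO(3)$, shows that the Chern character of the complexification
of $\gamma$ is, up to sign, the Thom class multiplied by
$$
\frac{2\sinh t}{t}=2+\frac{p_1}{3}+\cdots,\qquad p_1=t^2 .
$$
This evaluates to $\pm1$, as it does for a generator of $\pi_7(SO)$. Since $e$ is
injective on $\pi_7^s$, the three-sphere bundle $S(\R\oplus V)$ over $\CP^2$
generates $\pi_7^s=\Z/240$.

\section{Framed bordism and string structures}
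\label{sec:main}

Let $n\geq1$ and let $x\in\pi_n^s$ satisfy $\alpha(x)=0$. Because $\pi_n^s$ is
finite, a subgroup which contains an element contains its primary components.
By Theorem \ref{th:sullivan}(2) we can write
\begin{equation}
\label{eq:decomp}
x=J(f)+\sum_pc_p
\end{equation}
where $f\in\pi_n(\Spin)$ and $c_p\in i_*\pi_n(\Cok J_p)$. By Theorem
\ref{th:cok} each $c_p$ is the class of a flat framed $SU(p)$ bundle.

Suppose first that $n=4k-1$. By Theorem \ref{th:im} there is a $y$ for which
$J(f)-\lambda_2(y)$ has zero $e$-invariant. By Theorem \ref{th:sullivan}(3) this
difference can be absorbed into the $c_p$. So $x$ is the sum of an element of
the image of $\lambda_2$ and of classes $c_p$ with $p$ odd. In particular the
image of $\lambda_2$ contains the two-primary part of $\pi^s_{4k-1}$.

In the remaining dimensions $\pi_n(\Spin)$ is zero unless $n=8k$ or $n=8k+1$ with
$k\geq1$. It is then generated by the composite of a generator of
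$\pi_{8k-1}(\Spin)$ with $\eta$ or $\eta^2$, where $\eta$ is the Hopf map. So
$J(f)$ is $\eta$ or $\eta^2$ times a two-primary element of $\pi_{8k-1}^s$. The
image of $\lambda_2$ is an ideal, so it contains $J(f)$, and
\eqref{eq:decomp} again expresses $x$ in the required form. With
\eqref{eq:necessary} for the converse, this establishes our main result.

\begin{theorem}
\label{th:main}
Let $x\in\pi_n^s$ with $n\geq1$. Then $\alpha(x)=0$ if and only if $x$ is
represented by the disjoint union of a framed $SU(2)$ bundle and of flat framed
$SU(p)$ bundles for finitely many odd primes $p$. If the order of $x$ is a power
of two then only the $SU(2)$ bundle is needed. Thus the sequence
$$
\pi_n^s(MSO(3))\stackrel{\lambda_2}{\longrightarrow}\pi_n^s
\stackrel{\alpha}{\longrightarrow}KO_n
$$
is exact after localisation at two.
\end{theorem}

We now return to string structures. Those on a spin manifold $N$, when they
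exist, form a torsor for $H^3(N,\Z)$. A framing determines a string structure.
Changing the framing by $g\colon N\to\Spin(m)$, with $m$ large, changes the
string structure by $g^*\omega$, where $\omega$ is a generator of
$H^3(\Spin(m),\Z)$. By \cite{MurSte} this generator is, up to sign, the string
class of the path fibration. So $g^*\omega$ is the string class of a loop group
bundle on $N$, that is, the Dixmier-Douady class of its lifting bundle gerbe.
Combining Theorem \ref{th:main} with \eqref{eq:reframe}, and recalling that
$\alpha[N,g]$ is always zero, we obtain

\begin{theorem}
\label{th:string}
Let $x\in\pi_n^s$, with $n\geq1$, have order a power of two. Then $\alpha(x)=0$ if
and only if $x$ is obtained from a framed boundary $N$ by changing its framing by
a map $N\to\Spin$. In that case $N$ can be taken to be a linear three-sphere
bundle, and the image of $x$ in string bordism is represented by $N$ with the
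bounding string structure shifted by the string class of a loop group bundle.
\end{theorem}

The Witten genus, as a modular form, does not depend on the string structure.
Its refinement with values in topological modular forms \cite{AHR} does. By
Theorem \ref{th:string}, the image in $\pi_*\mathit{tmf}$ of any two-primary
class with $\alpha=0$ is the refined genus of a string boundary whose string
structure has been shifted by a lifting bundle gerbe. These images are non-zero
in infinitely many dimensions \cite{BMQ}.

\section{Conclusion}
Some group other than $SU(2)$ is needed at odd primes. Indeed
\eqref{eq:reframe} shows that framed $SU(2)$ bundles are reframed boundaries,
and by \cite{Kna} these do not give all odd torsion. For odd $p$ the proof shows
a little more than was stated. Every homomorphism to $PU(p)$ used in Section
\ref{sec:brauer} takes values in one Heisenberg group of order $p^3$, so the
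flat bundles of Theorem \ref{th:cok} can be chosen to have their holonomy in it.

Our results concern only that part of string bordism which comes from framed
manifolds, and they do not determine which framed manifolds are string
boundaries. They do suggest a question about this. The Kahn-Priddy map comes
from the unit complex numbers with the action of their automorphism group
$O(1)$, and $\lambda_2$ comes from the unit quaternions with the action of
$SO(3)$. The unit octonions, with the action of $G_2$, give in the same way a
stable map to the sphere from the Thom space of the seven-dimensional
representation of $G_2$. Is its two-primary image the group of framed manifolds
that bound string manifolds? The argument of Section \ref{sec:cok} does not
answer this, as it would need an analogue of Sullivan's splitting.

\end{document}
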